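# Pointwise Limit Theory and Simultaneous Confidence Corridors for Trend Filtering of Arbitrary Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Trend filtering fits a spline with data-selected knots by penalizing the $\ell_1$ norm of $k$th differences. Its mean squared error is well understood, but its pointwise theory has been confined to piecewise constant fits, $k=1$. We develop this theory for higher orders. A pointwise oracle inequality holds at every design point, with no assumption on the signal outside a neighborhood of that point. It leads to the exact order of the sup-norm error over Hölder balls, which is minimax for a suitable penalty. We derive the pointwise limit distribution under undersmoothing, optimal smoothing and oversmoothing. Finally, we show that the undersmoothed estimator is uniformly equivalent to an infeasible oracle whose error can be simulated. This gives asymptotically exact simultaneous confidence corridors of minimax width up to logarithmic factors.

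*Key words and phrases:* Limit distribution, Locally adaptive regression splines, Oracle efficiency, Total variation, Uniform convergence.

## 1. Introduction

Many signals are smooth in some regions and change abruptly in others. Trend filtering (Steidl, Didas and Neumann, 2006; Kim et al., 2009; Tibshirani, 2014) is a standard method for such data. It is the discrete form of the locally adaptive regression spline of Mammen and van de Geer (1997). Suppose that

$$Y_i=f_i+\sigma\varepsilon_i,\qquad f_i=f(i/n),\qquad i=1,\dots,n. \tag{1.1}$$

Let $(\Delta\theta)_i=\theta_{i+1}-\theta_i$ and $D=\Delta^k$. The trend filter of order $k\ge1$ is

$$\hat f=T_\lambda Y=\arg\min_{\theta\in\mathbb R^n}\Big\{\frac12\sum_{i=1}^n(Y_i-\theta_i)^2+\lambda\sum_{i=1}^{n-k}|(D\theta)_i|\Big\}. \tag{1.2}$$

It is a discrete spline of degree $k-1$.

For general $k$, the existing theory concerns average error. Mammen and van de Geer (1997) and Tibshirani (2014) established minimax rates under bounded variation. Guntuboyina et al. (2020) and Ortelli and van de Geer (2021) obtained faster rates for signals with few knots.

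Pointwise results are available for $k=1$, where the taut string describes the solution explicitly. See Mammen and van de Geer (1997) for limit distributions, and Davies and Kovac (2001), Dümbgen and Kovac (2009) and Zhang (2023) for error bounds. Chatterjee (2024) proved pointwise bounds for $k=1$ and for a new family of higher-order estimators, which differ from (1.2). Portnoy (1997) studied local rates for the related piecewise linear quantile smoothing spline. Van der Laan (2023) studied asymptotic normality of spline lasso fits under conditions on the selected working model. To our knowledge, three questions about (1.2) have remained open for $k\geq2$:

1. How large is the error at a given point, and in the supremum norm?
2. What is the limit distribution at a point?
3. Can the estimator be the center of a confidence corridor with asymptotically exact coverage?

We answer all three. Our approach is the one that Wang, Wang, Wang and Ogden (2020) used to construct simultaneous confidence corridors (SCCs) for mean images. They compare a penalized spline with an unpenalized one by subtracting the two optimality conditions, and they pass to the supremum norm by Markov's inequality. They then show that the estimator is uniformly equivalent to an infeasible oracle, and they simulate a quantile of the oracle's error.

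Their estimator is linear and their comparison is global. For trend filtering the knots are random, so we make the comparison on a single window. The tool is an energy estimate for the dual variable of (1.2). Its proof adapts the Caccioppoli inequality and the absorption argument of elliptic regularity theory (Giaquinta, 1983). Local perturbation arguments for other least squares estimators appear in Schmidt-Hieber and Zamolodtchikov (2024) and in arXiv:2612.09358.

Section 2 gives the rates and limit distributions. Section 3 constructs the SCCs, and Section 4 describes their computation. Section 5 discusses limitations. All proofs are in the Appendix.

## 2. Theoretical Properties of the Estimator

### 2.1. Notation and Conditions

Throughout, $n>2k$, and "polynomial" means a polynomial of degree less than $k$. For a design index $i$, let

$$W(H)=\{j\in\mathbb Z:|j-i|\le H\},\qquad I(H)=W(H)\cap[1,n],\qquad b_i(H)=\min_p\max_{j\in I(H)}|f_j-p(j)|,$$

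where $p$ ranges over polynomials. For $0<\beta\le k$, let $\mathcal H(\beta,L)$ consist of the functions $f$ such that every $x\in[0,1]$ admits a polynomial $p_x$ with $|f(x')-p_x(x')|\le L|x'-x|^\beta$ for all $x'\in[0,1]$. This class contains a standard Hölder ball of order $\beta$. The norm $\|\cdot\|_\infty$ is the maximum over the design points. Define

$$h_n=\Big(\frac{\lambda^2}{\sigma^2\log n}\Big)^{1/(2k-1)},\qquad \rho_n=\lambda h_n^{-k}=\sigma\Big(\frac{\log n}{h_n}\Big)^{1/2}.$$

We use the following conditions.

- **(A1)** The $\varepsilon_i$ are i.i.d. with mean 0 and variance 1, and $Ee^{t\varepsilon_i}\le e^{Kt^2}$ for all real $t$.
- **(A2)** $f\in\mathcal H(\beta,L)$, with $\beta$, $L$ and $\sigma$ fixed.
- **(A3)** $n^{\kappa}\le h_n\le n^{1-\kappa}$ for some $\kappa>0$.
- **(A4)** $L(h_n/n)^\beta\le\rho_n(\log n)^{-12k}$.

The quantity $h_n$ acts as a bandwidth, measured in design points. Condition (A3) excludes near interpolation and nearly polynomial fits. Condition (A4) asks for undersmoothing by a logarithmic factor and is needed only in Section 3.

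### 2.2. Pointwise and Uniform Rates

**Theorem 2.1.** *Let $k\ge1$, assume (A1), and let $f$ be arbitrary. There is $C=C(k,K)$ such that, for each $i$, $\lambda>0$ and $t\ge1$, with probability at least $1-2e^{-t^2}$,*

$$|\hat f_i-f_i|\le C\min_{1\le H\le n}\Big\{b_i(H)+\frac{\lambda}{H^k}+\frac{\sigma^2t^2H^{k-1}}{\lambda}\Big\}. \tag{2.1}$$

*With probability at least $1-2/n$, (2.1) holds with $t^2=\log n$ simultaneously for all $i$ and all $\lambda>0$.*

This is a local form of adaptivity. A singularity at distance $H$ from $i$ contributes at most $C\lambda H^{-k}$ to the bound, however large the singularity is. If $f$ is $\beta$-Hölder at the single point $i/n$, the choice $\lambda\asymp n^{\beta(2k-1)/(2\beta+1)}$ gives the optimal rate $n^{-\beta/(2\beta+1)}$ there, with no logarithmic loss. Boundary points are included. The last assertion of the theorem covers any data-driven $\lambda$.

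**Theorem 2.2.** *Let $k\ge1$, assume (A1)–(A3), and put*

$$\mathcal R_n=\rho_n+L^{k/(\beta+k)}(\lambda/n^k)^{\beta/(\beta+k)}.$$

*For some $C<\infty$, $\ \sup_{f\in\mathcal H(\beta,L)}P(\|\hat f-f\|_\infty>C\mathcal R_n)\to0$. If the errors are Gaussian, then for some $c>0$, $\ \sup_{f\in\mathcal H(\beta,L)}P(\|\hat f-f\|_\infty\ge c\mathcal R_n)\to1$.*

The choice $\lambda\asymp\{n^{\beta(2k-1)}(\log n)^{\beta+k}\}^{1/(2\beta+1)}$ gives $\mathcal R_n\asymp(\log n/n)^{\beta/(2\beta+1)}$, the minimax rate of Stone (1982). The lower bound shows that no other order of $\lambda$ allowed by (A3) attains this rate.

### 2.3. Limit Distributions

Let $\mathbb B$ be a two-sided Brownian motion and put $X_c(t)=\mathbb B(t)+ct^{k+1}/(k+1)$. Consider pairs $(U,Z)$ of continuous functions on $\mathbb R$ for which $U^{(k)}$ is a Radon measure. With derivatives taken in the sense of distributions, introduce the two systems

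$$(-1)^kZ^{(k)}=X_c'-U,\qquad |Z|\le1,\qquad Z\,U^{(k)}=|U^{(k)}|; \tag{2.2}$$

$$(-1)^kZ^{(k)}=U-X_1',\qquad 0\le Z(t)=O(1+|t|),\qquad U^{(k)}\ge0,\qquad Z\,U^{(k)}=0. \tag{2.3}$$

**Theorem 2.3.** *Let $k\ge2$. Almost surely, each system has a solution, and its first component is unique. Call these components $U_c$ and $U_*$. The variables $U_c(0)$ and $U_*(0)$ are nondegenerate.*

*Assume (A1), and let $f$ be $C^k$ near $x_0\in(0,1)$. Put $a=f^{(k)}(x_0)/k!$, $i_0=\lfloor nx_0\rfloor$ and $g_n=(\lambda/\sigma)^{2/(2k-1)}$.*

*(i) If $g_n\to\infty$ and $g_n^{k+1/2}n^{-k}\to\tau\in[0,\infty)$, then*

$$\sigma^{-1}g_n^{1/2}(\hat f_{i_0}-f_{i_0})\xrightarrow{d}U_{a\tau/\sigma}(0).$$

*(ii) If $g_n^{k+1/2}n^{-k}\to\infty$, $\lambda=o(n^k)$ and $a>0$, then*

$$(\sigma^{2k}a)^{-1/(2k+1)}\,n^{k/(2k+1)}(\hat f_{i_0}-f_{i_0})\xrightarrow{d}U_*(0).$$

The case $a<0$ of (ii) follows by changing the sign of $Y$. The penalty that is optimal for mean squared error corresponds to $0<\tau<\infty$.

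Part (ii) has no analogue for linear smoothers. At a point where $f^{(k)}\ne0$, oversmoothing does not damage the rate, and the limit does not depend on $\lambda$. For $k=2$, (2.3) is a rescaling of the system that defines the invelope of Groeneboom, Jongbloed and Wellner (2001), which governs convex least squares regression. The estimator thus behaves as if the sign of $f''$ were known. Balabdaoui and Wellner (2007) introduced higher-order versions of the invelope.

## 3. Simultaneous Confidence Corridors

Let $\xi=(\xi_1,\dots,\xi_n)$ have independent standard normal entries, and define the oracle

$$\bar f=f+T_\lambda(\sigma\xi).$$

This is the fit that one would obtain with Gaussian errors and the infeasible penalty $\lambda\|D(\theta-f)\|_1$. Its error is not Gaussian, but the law of that error does not depend on $f$. Put $\delta_n=\rho_n(\log n)^{-3(k-1)}$.

**Theorem 3.1.** *Let $k\ge2$ and assume (A1)–(A4). The errors $\varepsilon$ and $\xi$ can be constructed on one probability space so that, for some $C$,*

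$$\sup_{f\in\mathcal H(\beta,L)}P\big(\|\hat f-\bar f\|_\infty>C\delta_n\big)\to0.$$

*Moreover, for every fixed $A>0$,*

$$\sup_xP\big(\big|\,\|\bar f-f\|_\infty-x\,\big|\le A\delta_n\big)\to0.$$

Let $q_{1-\alpha}(s)$ be the $(1-\alpha)$ quantile of $\|T_\lambda(s\xi)\|_\infty$. Estimate $\sigma^2$ by the usual difference-based estimator

$$\hat\sigma^2=\Big\{(n-k)\binom{2k}{k}\Big\}^{-1}\sum_{i=1}^{n-k}(DY)_i^2.$$

**Corollary 3.1.** *Under the conditions of Theorem 3.1, for every $\alpha\in(0,1)$,*

$$\sup_{f\in\mathcal H(\beta,L)}\Big|P\big\{f_i\in\hat f_i\pm q_{1-\alpha}(\hat\sigma)\text{ for all }i\big\}-(1-\alpha)\Big|\to0,$$

*and $q_{1-\alpha}(\hat\sigma)=O_P(\rho_n)$.*

With equality in (A4), $\rho_n$ exceeds the minimax rate by the factor $(\log n)^{12k/(2\beta+1)}$.

## 4. Implementation

The corridor requires only a solver for (1.2).

1. Compute $\hat f=T_\lambda Y$ and $\hat\sigma$.
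2. Draw independent standard normal vectors $\xi^{(1)},\dots,\xi^{(B)}$ and compute each $\|T_\lambda(\hat\sigma\xi^{(b)})\|_\infty$ with the same $\lambda$.
3. Let $\hat q$ be the empirical $(1-\alpha)$ quantile of these values, and report $\hat f\pm\hat q$.

The simulation accounts for both knot selection and boundary effects.

## 5. Discussion

All of the results come from one deterministic fact: on a window of length $H$, the data outside the window can change the fit by at most $C\lambda H^{1/2-k}$ in $\ell_2$ norm on the inner half. This locality takes the place of linearity in the oracle argument.

We have treated equally spaced designs with homoscedastic errors. The limit laws and corridors are proved for $k\ge2$, and the oversmoothed limit requires $f^{(k)}(x_0)\ne0$. The corridors use a deterministic $\lambda$, and the exponent in (A4) has not been optimized. We have not studied their finite-sample coverage. The extension to images remains open, since our energy estimate uses the one-dimensional structure of the dual problem.

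## Appendix. Technical Proofs

The letters $c$ and $C$ denote positive constants that may change from line to line. In Section A.1 they depend only on $k$.

### A.1. Properties of Discrete Splines

Sequences are indexed by $\mathbb Z$ and are extended by zero where necessary. The adjoint of $D$ is given by $(D^*z)_j=(-1)^k(Dz)_{j-k}$. For an integer interval $J=[j_1,j_2]$ with $|J|>k$, let $J^\circ=[j_1,j_2-k]$ and

$$\|v\|_J^2=\sum_{j\in J}v_j^2,\qquad V_J(v)=\sum_{j\in J^\circ}|(Dv)_j|,\qquad S_J(v)=\max_{J'\subset J}\Big|\sum_{j\in J'}v_j\Big|,$$

where $J'$ ranges over subintervals.

Let $\Pi_Jv$ be the unpenalized least squares polynomial fit to $v$ on $J$. Its residual is orthogonal to polynomials. Hence there is a unique $s$ supported on $J^\circ$ with

$$(v-\Pi_Jv)1_J=D^*s.$$

Put $\nu_J(v)=\max|s|$. This seminorm vanishes on polynomials.

**Lemma A.1.** *For $0\le m<k$,*

$$\max_J|\Pi_Jv|\le C|J|^{-1}S_J(v),\qquad \nu_J(v)\le C|J|^{k-1}S_J(v), \tag{A.1}$$

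$$\max|\Delta^mv|\le C\big\{|J|^{-m-1/2}\|v\|_J+|J|^{k-1-m}V_J(v)\big\}, \tag{A.2}$$

*where the last maximum is over differences formed within $J$.*

*Proof.* Equivalence of norms on polynomials gives the Markov inequality

$$\max|\Delta^mp|\le C|J|^{-m-1/2}\|p\|_J.$$

Apply it to an orthonormal polynomial basis and sum by parts. This gives the first bound in (A.1). Up to sign, $s$ is the $k$-fold cumulative sum of $(v-\Pi_Jv)1_J$, which gives the second.

For (A.2), let $p$ interpolate $v$ at the first $k$ points of $J$. Then $|\Delta^m(v-p)|\le|J|^{k-1-m}V_J(v)$. Apply the Markov inequality to $p$. ∎

Let $T^Jy$ be the trend filter computed from the data in $J$ only. By the optimality conditions, $\theta=T^Jy$ if and only if some $z$ supported on $J^\circ$ satisfies

$$(y-\theta)1_J=D^*z,\qquad |z|\le\lambda,\qquad z_j(D\theta)_j=\lambda|(D\theta)_j|\quad(j\in J^\circ). \tag{A.3}$$

In particular, $|y-\theta|\le2^k\lambda$. Adding a polynomial to $y$ adds the same polynomial to $\theta$.

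**Lemma A.2 (Energy estimate).** *Let $H\ge4k$ and suppose that $|v|\le\Lambda$ on $W(H)$. Put $w=-D^*v$ and $e_j=v_j(Dw)_j$. Then*

$$\sum_{W(H/2)}(w^2+e_+)\le C\big(\Lambda^2H^{1-2k}+E\big),\qquad\text{where }E=\sum_{W(H-k)}e_-.$$

*Proof.* Put $\tilde H=H-k$ and $\Phi(r)=\sum_{W(r)}(w^2+e_+)$. Choose $r\in[0,\tilde H]$ to maximize $(\tilde H-r)^{2k}\Phi(r)$. We may assume that the maximum is positive. With $u=(\tilde H-r)/2$, maximality gives

$$\Phi(r+u)\le4^k\Phi(r).$$

It suffices to prove that

$$\Phi(r)\le C(\Lambda^2Hu^{-2k}+E). \tag{A.4}$$

Indeed, $(H/4)^{2k}\Phi(H/2)\le(2u)^{2k}\Phi(r)$ and $u\le H$.

Let $\eta>0$ be a small constant and $u_0=u_0(\eta,k)$ a large one. If $u\le u_0$, then (A.4) follows from the trivial bound $\Phi(\tilde H)\le C\Lambda^2H$.

Otherwise, choose $0\le\chi\le1$ equal to 1 on $W(r)$ and supported in $W(r+u/2)$, with $|\Delta^m\chi|\le Cu^{-m}$ for $m\le k$. The discrete Leibniz rule gives $D^*(\chi v)=-\chi w+Q$. Here $Q$ is a sum of products of shifts of $\Delta^{k-m}\chi$ and $\Delta^mv$, with $m<k$. Summation by parts yields

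$$\sum\chi(w^2+e)=\sum Qw.$$

Cover the indices involved in $Q$ by intervals of length comparable to $\eta u$ that lie in $W(r+u)$ and have bounded overlap. On each such interval $J$, the Cauchy–Schwarz inequality gives $V_J(v)\le|J|^{1/2}\|w\|_J$. By (A.2),

$$\Big(\sum Q^2\Big)^{1/2}\le C_\eta u^{-k}\Lambda H^{1/2}+C\eta\,\Phi(r+u)^{1/2}.$$

Consequently,

$$\Phi(r)\le E+C_\eta u^{-k}\Lambda H^{1/2}\Phi(r)^{1/2}+C\eta\,\Phi(r).$$

Taking $\eta$ small proves (A.4). ∎

In the next two lemmas, $4k\le H\le n$, $I=I(H)$ and $I'=I(H/2)$. The fits may be computed on any subintervals of $[1,n]$ that contain $I$.

An index $j\in W(H-k)$ either belongs to $I^\circ$ or lies outside $[1,n-k]$. In the second case, all the dual vectors below vanish at $j$. The arguments therefore apply at the boundary as well.

**Lemma A.3 (Penalized and unpenalized fits).** *If $\theta$ is a fit to $y$ and $\nu_I(y)\le\lambda/2$, then*

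$$\max_{I'}|\theta-\Pi_Iy|\le C\lambda H^{-k},\qquad V_{I'}(\theta)\le C\lambda H^{1-2k}.$$

*Proof.* Write $(y-\Pi_Iy)1_I=D^*s$, take $z$ from (A.3), and set $v=z-s$. Then $|v|\le2\lambda$, and $w=-D^*v$ equals $\theta-\Pi_Iy$ on $I$. On $I^\circ$ we have $e\ge\lambda|D\theta|/2$. Thus $E=0$, and Lemma A.2 gives

$$\|w\|_{I'}^2+\lambda V_{I'}(\theta)\le C\lambda^2H^{1-2k}.$$

Since $|I'|\asymp H$, inequality (A.2) with $m=0$ completes the proof. ∎

**Lemma A.4 (Locality).** *Let $\theta$ and $\theta'$ be fits to $y$ and $y'$, and suppose that $\delta=\nu_I(y-y')\le\lambda$. Then*

$$\|\theta-\theta'-\Pi_I(y-y')\|_{I'}^2\le C\big\{\lambda^2H^{1-2k}+\delta V_I(\theta-\theta')\big\}.$$

*Proof.* Let $z,z'$ be the dual vectors, and let $s$ be the sequence that defines $\nu_I(y-y')$. Set $v=z-z'-s$. Then $|v|\le3\lambda$ and $w=\theta-\theta'-\Pi_I(y-y')$ on $I$. By (A.3), $(z-z')D(\theta-\theta')\ge0$ on $I^\circ$. Hence $e_-\le\delta|D(\theta-\theta')|$ there, and Lemma A.2 applies. ∎

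### A.2. Convergence of the Penalized Estimator

**Proof of Theorem 2.1.** Let $H$ attain the minimum in (2.1). Put

$$b=b_i(H),\qquad h=\{\lambda/(\sigma t)\}^{2/(2k-1)},\qquad H'=c\min\{H,(\lambda/b)^{1/k},h\},$$

with $c$ small. If $h<H$, then $\lambda h^{-k}=\sigma^2t^2h^{k-1}/\lambda\le\sigma^2t^2H^{k-1}/\lambda$. In all cases, therefore, $\lambda H'^{-k}$ is at most a constant times the minimum in (2.1). Also,

$$b+\sigma tH'^{-1/2}\le C\lambda H'^{-k}.$$

Suppose that $H'\ge4k$ and let $I=I(H')$. By the exponential maximal inequality, $S_I(\varepsilon)\le CtH'^{1/2}$ with probability at least $1-2e^{-t^2}$. On this event, (A.1) gives

$$\nu_I(Y)\le C(bH'^k+\sigma tH'^{k-1/2})\le\lambda/2,\qquad |(\Pi_IY)_i-f_i|\le C(b+\sigma tH'^{-1/2}).$$

Lemma A.3 now proves (2.1). If $H'<4k$, use instead $|\hat f_i-f_i|\le2^k\lambda+\sigma|\varepsilon_i|$ on the event $|\varepsilon_i|\le Ct$.

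Finally, a union bound shows that, with probability at least $1-2/n$,

$$\Big|\sum_{j\in J}\varepsilon_j\Big|\le C(|J|\log n)^{1/2}\quad\text{for all intervals }J. \tag{A.5}$$

On this event the argument works for every $i$ and $\lambda$. ∎

**Proof of Theorem 2.2.** Put $H_b=(\lambda n^\beta/L)^{1/(\beta+k)}$, which tends to infinity. Then $\mathcal R_n=\lambda h_n^{-k}+\lambda H_b^{-k}$. The upper bound is (2.1) with $H=\min(h_n,H_b)$.

For the lower bound, first take $f=0$ and $H=Ah_n$, with $A$ a large constant. Place at least $n^{\kappa/2}$ disjoint translates $\varphi$ of a smooth nonnegative bump of height 1 and width $H$ in $[1,n]$. By (A.3), each satisfies

$$|\langle\varphi,Y-\hat f\rangle|=|\langle D\varphi,z\rangle|\le C\lambda H^{1-k}=CA^{1/2-k}\sigma(H\log n)^{1/2}.$$

The variables $\langle\varphi,Y\rangle$ are independent centered Gaussians with variance of order $\sigma^2H$. With probability tending to one, their maximum exceeds $c\sigma(H\log n)^{1/2}$, where $c$ does not depend on $A$. For large $A$, it follows that $\|\hat f\|_\infty\ge c'\rho_n$.

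This proves the claim unless $H_b\le c_0h_n$, where $c_0$ is as small as we wish. In that case let $i=\lfloor n/2\rfloor$, let $\psi$ be a nonzero smooth bump supported in $[-1,1]$, and define

$$s(x)=c_1\lambda\psi\{(x-i)/H_b\},\qquad f(x)=(D^*s)(nx).$$

Here $D^*$ acts with unit steps on functions of a real variable. The function $f$ is an average of translates of $\pm c_1\lambda H_b^{-k}\psi^{(k)}\{(nx-i)/H_b\}$, and $\lambda H_b^{-k}=L(H_b/n)^\beta$. For small $c_1$ we thus have $f\in\mathcal H(\beta,L)$ and $\|f\|_\infty\ge c\lambda H_b^{-k}$.

Take $I=I(c_2h_n)$ with $c_2$ small, and let $c_0$ be much smaller than $c_2$. The support of $f$ then lies in $I'$, and $\Pi_If=0$ and $\nu_I(f)\le\lambda/4$. On the event (A.5), Lemma A.3 and (A.1) give $|\hat f|\le C\rho_n$ on $I'$. For small $c_0$, the error is therefore at least $c\lambda H_b^{-k}/2$. ∎

### A.3. Limit Distributions

The following lemma controls the dual variable under oversmoothing.

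**Lemma A.5.** *Given $C_0$, there are constants $\vartheta,c,C,H_{\min}>0$, depending only on $k$ and $C_0$, with the following property. Let $Y=f+\omega$, define $H_0$ by $2\lambda=\vartheta H_0^{2k}$, and put $H_l=4^{-l}H_0$. Suppose that $W(3H_0)\subset[1,n-k]$ and that $1\le Df\le C_0$ on this set. Suppose also that $H_m\ge H_{\min}$ and*

$$S_{W(2H_l)}(\omega)\le cH_l^{k+1}\qquad(0\le l\le m).$$

*Then $V_{W(H_m/4)}(\hat f)\le CH_m$. Moreover, on $W(H_m/4)$ the fit $\hat f$ and its dual vector $z$ satisfy*

$$0\le\lambda-z\le CH_m^{2k},\qquad |\hat f-f|\le CH_m^k.$$

*Proof.* Put $\zeta=\lambda-z$. We show by induction that, for $H=H_0,\dots,H_{m+1}$,

$$\max_{W(H)}\zeta\le\vartheta H^{2k},\qquad V_{W(H)}(\hat f)\le A H. \tag{A.6}$$

The constants are chosen in the order $A,\eta,\vartheta,c,H_{\min}$, with $\vartheta\le1$. Until the last step, $C$ is independent of all of them.

*Initial step.* The first bound holds at $H_0$ because $\zeta\le2\lambda$. Consider windows $J$ centered in $W(H_0)$ with radius $c_1\lambda^{1/(2k)}$, where $c_1=c_1(k,C_0)$ is small. By (A.1), $\nu_J(f)\le\lambda/4$, and $\nu_J(\omega)\le\lambda/4$ if $c$ is small. Apply Lemma A.3 to these windows and add the results. This gives $V_{W(H_0)}(\hat f)\le CH_0$.

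*Inductive step.* Assume (A.6) at $H=H_l$, where $l\le m$. Let $I=W(H)$ and write $(\omega-\Pi_I\omega)1_I=D^*s$. For small $c$, (A.1) gives

$$\max|s|\le\vartheta^2H^{2k}/(A+C_0).$$

Set $v=-(\zeta+s)$. On $I$ we have $|v|\le2\vartheta H^{2k}$ and $w=-D^*v=\hat f-f-\Pi_I\omega$. By (A.3), $\zeta D\hat f=-2\lambda(D\hat f)_-$. Therefore

$$e\ge\zeta+2\lambda(D\hat f)_--|s|(C_0+|D\hat f|)\quad\text{on }I^\circ.$$

The last term sums to at most $C\vartheta^2H^{2k+1}$. Lemma A.2 yields

$$\sum_{W(H/2)}\big\{w^2+\zeta+\lambda(D\hat f)_-\big\}\le C\vartheta^2H^{2k+1}. \tag{A.7}$$

Take a cutoff $0\le\chi\le1$ equal to 1 on $W(H/4)$ and supported in $W(H/2-k)$, with $|D\chi|\le CH^{-k}$. Since $\lambda\ge\vartheta H^{2k}/2$, (A.7) gives

$$\sum\chi|D\hat f|=\sum\chi Df+\langle D^*\chi,w\rangle+2\sum\chi(D\hat f)_-\le CH.$$

This proves the second bound in (A.6) at $H/4$, provided that $A$ is large.

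Next, (A.7) and the bound on $|v|$ give $\|v\|_{W(H/2)}^2\le C\vartheta^3H^{4k+1}$. Apply (A.2) to $v$ on subintervals $J\subset W(H/2)$ of length comparable to $\eta H$, using $V_J(v)\le|J|^{1/2}\|w\|_J$. We obtain

$$\max_{W(H/4)}\zeta\le C\big(\vartheta^{3/2}\eta^{-1/2}+\vartheta\eta^{k-1/2}+\vartheta^2\big)H^{2k}.$$

This is at most $\vartheta(H/4)^{2k}$ if first $\eta$ and then $\vartheta$ is small. The induction is complete.

Finally, the bound on $|\hat f-f|$ follows from (A.6), (A.7), (A.2) and $\max_I|\Pi_I\omega|\le CH^k$. ∎

**Proof of Theorem 2.3.**

*Step 1: uniqueness.* Lemma A.2 holds for functions on $\mathbb R$, with derivatives in place of differences and with $e$ a measure. The proof is the same, except that the case $u\le u_0$ is not needed.

Let $(U_1,Z_1)$ and $(U_2,Z_2)$ solve one of the systems for the same Brownian path. Put $v=Z_1-Z_2$ for (2.2), and $v=Z_2-Z_1$ for (2.3). In both cases,

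$$w=U_1-U_2=-(-1)^kv^{(k)},\qquad v\,w^{(k)}\ge0,\qquad \sup_{[-H,H]}|v|=O(H).$$

Hence $\int_{-H/2}^{H/2}w^2=O(H^{3-2k})$. Letting $H\to\infty$ shows that $U_1=U_2$.

*Step 2: rescaling.* Let $h=g_n$ in case (i), and $h=(\sigma n^k/a)^{2/(2k+1)}$ in case (ii). Let $p_j$ be the value at $j/n$ of the Taylor polynomial of $f$ at $x_0$ of degree $k-1$. For $j=i_0+ht$, define

$$U_n(t)=\frac{h^{1/2}(\hat f_j-p_j)}{\sigma},\qquad Z_n(t)=\frac{z_j}{\sigma h^{k-1/2}}\ \text{ in (i)},\qquad Z_n(t)=\frac{\lambda-z_j}{\sigma h^{k-1/2}}\ \text{ in (ii)}.$$

Let $X_n(0)=0$, and let $X_n$ have increment $(Y_j-p_j)/(\sigma h^{1/2})$ over $[t-1/h,t]$. Interpolate these functions linearly. Let $\mu_n$ put mass $h^{k-1/2}(D\hat f)_j/\sigma$ at $t$.

By Donsker's theorem, $X_n$ converges in distribution, locally uniformly, to $X_{a\tau/\sigma}$ in case (i) and to $X_1$ in case (ii).

*Step 3: local bounds.* We claim that $\sup|U_n|$, $\sup|Z_n|$ and the mass of $|\mu_n|$ are $O_P(1)$ on every compact interval.

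In case (i), $|Z_n|\le1$. For a window $I$ of radius $\eta h$, with $\eta\le1$, centered in the given compact range, (A.1) gives

$$\nu_I(Y)\le C\lambda\eta^{k-1}\sup|X_n|.$$

The supremum is over a slightly larger compact interval. The right side is at most $\lambda/2$ for some random $\eta$ with $\eta^{-1}=O_P(1)$. Lemma A.3 and (A.1) prove the claim.

In case (ii), divide $Y$ and $\lambda$ by $an^{-k}$. Then $1\le Df\le2\,k!$ near $i_0$, and the noise is $\omega=h^{k+1/2}\varepsilon$. The assumptions on $\lambda$ give $H_0/h\to\infty$ and $H_0=o(n)$.

The noise condition of Lemma A.5 fails at scale $H$ with probability at most $2\exp\{-c(H/h)^{2k+1}\}$. For fixed $M\ge1$, apply that lemma with $H_m/4\in[Mh,4Mh)$. Outside an event of probability $C\exp(-cM^{2k+1})$, the three quantities are bounded on $[-M,M]$, and $Z_n\le CM^{2k}$ there. This proves the claim.

The same bound on $Z_n$ holds around every fixed center. Take $M=N^{1/(2k)}$ and cover $[-N,N]$ by such windows. We find that

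$$\limsup_nP\Big(\sup_{[-N,N]}Z_n>CN\Big)\le CNe^{-cN}. \tag{A.8}$$

*Step 4: passage to the limit.* Since $k\ge2$, (A.2) with $m=1$ bounds the slope of $U_n$ on compact sets.

By (A.3), the rescaled $(k-1)$th difference of $Z_n$ equals $X_n$ minus a Riemann sum of $U_n$, up to sign, a shift and an additive constant. Thus $Z_n$ is locally a polynomial plus a function with bounded values and slope. As $Z_n$ is bounded, Markov's inequality bounds its slope too.

It follows that $(X_n,U_n,Z_n,\mu_n)$ is tight for locally uniform convergence of the functions and vague convergence of the measures. Let $(X,U,Z,\mu)$ be a subsequential limit. By Skorokhod's theorem we may assume almost sure convergence, jointly with the local masses of $|\mu_n|$. Summation by parts against smooth test functions gives $\mu=U^{(k)}$ and the differential equation in (2.2) or (2.3).

In case (i), $|\mu_n|=Z_n\mu_n$ converges to $Z\mu$. Thus $|\mu|\le Z\mu$, and equality holds because $|Z|\le1$.

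In case (ii), $z_j=-\lambda$ would force $Z_n=2(g_n/h)^{k-1/2}\to\infty$. On each compact interval we therefore eventually have $\mu_n\ge0$ and $Z_n\mu_n=0$. These relations pass to the limit. The growth condition in (2.3) follows from (A.8) and the Borel–Cantelli lemma.

Solutions therefore exist, since every $c$ arises from some choice of $f$ and $\lambda$. Any two subsequential limits can be coupled with the same $X$, and Step 1 shows that their components $U$ agree. Hence $U_n$ converges in distribution. Since $h^{1/2}(f_{i_0}-p_{i_0})\to0$, statements (i) and (ii) follow.

*Step 5: nondegeneracy.* Write $c=1$ for system (2.3). A time shift changes the drift $ct^k$ by a polynomial, so uniqueness implies that $U(t)-ct^k$ is stationary. If $U(0)$ were a constant $u$, we would have $U(t)=ct^k+u$ for all $t$.

Test the differential equation against $\varphi(t/H)$, where $\varphi$ is a smooth bump. This gives

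$$\int\varphi(t/H)\,d\mathbb B(t)-uH\int\varphi=O(H^{2-k})\quad\text{almost surely}.$$

That is impossible, because the left side is Gaussian with variance of order $H$. ∎

### A.4. Simultaneous Confidence Corridors

We use two published results.

* **Strong approximation** (Komlós, Major and Tusnády, 1976). Under (A1), $\varepsilon$ and $\xi$ can be coupled so that $S_{[1,n]}(\varepsilon-\xi)\le C\log n$ with probability tending to one.
* **Nazarov's inequality** (see Chernozhukov, Chetverikov and Kato, 2017). If $G_1,\dots,G_N$ are independent Gaussian variables with arbitrary means and variances at least $s^2$, then $P(x\le\max_mG_m\le x+\delta)\le(\delta/s)\{(2\log N)^{1/2}+2\}$ for all $x$ and $\delta>0$.

Write $h=h_n$, $\ell=\log n$, $R=\ell^3$ and $H=Rh$, so that $\delta_n=\rho_nR^{1-k}$. For a small fixed $c_0$, call $y$ *regular* if $\nu_J(y)\le\lambda/2$ for all intervals with $k<|J|\le c_0h$.

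**Lemma A.6.** *Let $y$ and $y'$ be regular, and let $\theta,\theta'$ be their fits on intervals containing $I=I(H)$. If $\nu_I(y-y')=O(\lambda R^{-2k})$, then*

$$|\theta_i-\theta_i'-\{\Pi_I(y-y')\}_i|\le C\delta_n.$$

*Proof.* Apply Lemma A.3 with radius $c_0h/3$ inside the range of each fit. It gives

$$V_J(\theta)+V_J(\theta')\le C\lambda h^{1-2k}\quad\text{whenever }J\subset I,\ |J|\le h.$$

Therefore $V_I(\theta-\theta')\le CR\lambda h^{1-2k}$. By Lemma A.4, $w=\theta-\theta'-\Pi_I(y-y')$ satisfies

$$\|w\|_{I'}^2\le C\lambda^2h^{1-2k}R^{1-2k}=C\rho_n^2hR^{1-2k}.$$

Now apply (A.2) on an interval $J\subset I'$ that contains $i$ and has length comparable to $h/R$. Both terms on its right side are $O(\rho_nR^{1-k})$. ∎

**Proof of Theorem 3.1.** Work on the event on which the strong approximation holds and (A.5) holds for both $\varepsilon$ and $\xi$. Its probability tends to one, and it does not depend on $f$. By (A.1) and (A4), the vectors $Y$ and $s\xi$, for $0<s\le2\sigma$, are regular on this event.

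For every center $i$, the same bounds and (A3) give

$$\nu_I(Y-\sigma\xi)\le C\lambda\big\{R^{k+\beta}\ell^{-12k}+R^{k-1}(\ell/h)^{1/2}\big\}\le C\lambda R^{-2k},$$

$$|\{\Pi_I(Y-\sigma\xi)\}_i-f_i|\le C\{L(H/n)^\beta+\sigma\ell/H\}\le C\delta_n.$$

Lemma A.6 proves the first assertion.

For the second, partition $[1,n]$ into consecutive blocks $J_m$ with lengths between $H$ and $3H$. Let $J_m^+$ be the union of $J_m$ and its neighbors, and define

$$M_m^\pm=\max_{i\in J_m}\pm\{T^{J_m^+}(\sigma\xi)\}_i,\qquad M=\max_{m,\pm}M_m^\pm.$$

Lemma A.6 with $y=y'=\sigma\xi$ shows that, on the event above,

$$\big|\,\|T_\lambda(\sigma\xi)\|_\infty-M\,\big|\le C\delta_n.$$

Divide the variables $M_m^\pm$ into six classes according to the sign and to $m$ modulo 3. Within a class, the sets $J_m^+$ are disjoint.

Trend filtering commutes with adding a constant. Hence $M_m^\pm$ is $\pm\sigma$ times the mean of $\xi$ on $J_m^+$, plus a function of the centered errors on that interval. The means are independent Gaussians with variance at least $1/(9H)$, and they are independent of the centered errors. Condition on the centered errors and apply Nazarov's inequality in each class. For any fixed $A$, this gives

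$$\sup_xP(|M-x|\le A\delta_n)\le CA\,\delta_n(H\ell)^{1/2}/\sigma=CA\,\ell R^{3/2-k}\le CA\,\ell^{-1/2}.$$

The second assertion follows. ∎

**Proof of Corollary 3.1.** Let $F_s$ be the distribution function of $\|T_\lambda(s\xi)\|_\infty$. Theorem 3.1 implies that the largest jump of $F_\sigma$ tends to zero and that

$$\sup_{f\in\mathcal H(\beta,L)}\sup_x\big|P(\|\hat f-f\|_\infty\le x)-F_\sigma(x)\big|\to0. \tag{A.9}$$

Suppose that $|s/\sigma-1|\le R^{-3k}$. On the event used above, (A.1) gives

$$\nu_I\{(s-\sigma)\xi\}\le C\lambda R^{-2k},\qquad \max_I|\Pi_I\{(s-\sigma)\xi\}|\le C\delta_n.$$

Lemma A.6 yields $\|T_\lambda(s\xi)-T_\lambda(\sigma\xi)\|_\infty\le C\delta_n$. By the second assertion of Theorem 3.1, $\sup_x|F_s(x)-F_\sigma(x)|\to0$ uniformly over such $s$.

Under (A2), $|Df|\le CLn^{-\beta}$. Thus $\hat\sigma-\sigma=O_P(n^{-1/2}+n^{-\beta})$ uniformly in $f$, and $\hat\sigma$ lies in the required range with probability tending to one.

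For every small $\eta>0$, it follows that $q_{1-\alpha}(\hat\sigma)$ lies between $q_{1-\alpha-\eta}(\sigma)$ and $q_{1-\alpha+\eta}(\sigma)$ with probability tending to one. Combine this with (A.9) and let $\eta\to0$ to obtain the coverage statement. Finally, Theorem 2.1 with $f=0$ and $H=h_n$ gives $q_{1-\alpha+\eta}(\sigma)\le C\rho_n$ for large $n$. ∎

## References

Balabdaoui, F. and Wellner, J. A. (2007). Estimation of a $k$-monotone density: limit distribution theory and the spline connection. *Ann. Statist.* 35.

Chatterjee, S. (2024). Minmax trend filtering. arXiv preprint.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2017). Detailed proof of Nazarov's inequality. arXiv preprint.

Davies, P. L. and Kovac, A. (2001). Local extremes, runs, strings and multiresolution. *Ann. Statist.* 29.

Dümbgen, L. and Kovac, A. (2009). Extensions of smoothing via taut strings. *Electron. J. Stat.* 3.

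Giaquinta, M. (1983). *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems.* Princeton University Press.

Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001). A canonical process for estimation of convex functions: the "invelope" of integrated Brownian motion $+t^4$. *Ann. Statist.* 29.

Guntuboyina, A., Lieu, D., Chatterjee, S. and Sen, B. (2020). Adaptive risk bounds in univariate total variation denoising and trend filtering. *Ann. Statist.* 48.

Kim, S.-J., Koh, K., Boyd, S. and Gorinevsky, D. (2009). $\ell_1$ trend filtering. *SIAM Rev.* 51.

Komlós, J., Major, P. and Tusnády, G. (1976). An approximation of partial sums of independent RV's, and the sample DF. II. *Z. Wahrsch. Verw. Gebiete* 34.

Mammen, E. and van de Geer, S. (1997). Locally adaptive regression splines. *Ann. Statist.* 25.

Ortelli, F. and van de Geer, S. (2021). Prediction bounds for higher order total variation regularized least squares. *Ann. Statist.* 49.

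Portnoy, S. (1997). Local asymptotics for quantile smoothing splines. *Ann. Statist.* 25.

Schmidt-Hieber, J. and Zamolodtchikov, P. (2024). Local convergence rates of the nonparametric least squares estimator with applications to transfer learning. *Bernoulli* 30.

Steidl, G., Didas, S. and Neumann, J. (2006). Splines in higher order TV regularization. *Int. J. Comput. Vis.* 70.

Stone, C. J. (1982). Optimal global rates of convergence for nonparametric regression. *Ann. Statist.* 10.

*Sup-norm convergence rates of nonparametric least squares estimators via local perturbations* (2026). arXiv:2612.09358.

Tibshirani, R. J. (2014). Adaptive piecewise polynomial estimation via trend filtering. *Ann. Statist.* 42.

van der Laan, M. (2023). Higher order spline highly adaptive lasso estimators of functional parameters: pointwise asymptotic normality and uniform convergence rates. arXiv preprint.

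Wang, Y., Wang, G., Wang, L. and Ogden, R. T. (2020). Simultaneous confidence corridors for mean functions in functional data analysis of imaging data. *Biometrics* 76. arXiv:2106.02718.

Zhang, T. (2023). Element-wise estimation error of a total variation regularized estimator for change point detection. arXiv preprint.
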